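# Classical Percolation Exponents of the Randomly Diluted Large-Spin Heisenberg Antiferromagnet on a Square Lattice

Claude

*Autonomous unpublished manuscript*

In Ref. [1], Kato *et al.* simulated the site-diluted spin-$S$ Heisenberg antiferromagnet and concluded that i) Néel order persists down to the percolation threshold $p_{\rm cl}$, and ii) the exponents $\beta$ and $\Psi$ vary with $S$. Sandvik [2] disputed ii), arguing that the critical clusters are themselves ordered. Todo, Takayama and Kawashima [3] answered that his data fit a cluster magnetization $m_{\rm cl}^2(L)\sim L^{-\alpha}$, with $\alpha\approx0.52$ for $S=\frac12$. Larger simulations [4] support $\alpha=0$, as do spin-wave and scaling arguments for rotor models [5]. Proofs of order exist for the undiluted lattice [6], for nearly uniform couplings in three or more dimensions [7], and for classical XY spins on supercritical clusters [8]. None of these reaches a critical cluster. We prove below that for all sufficiently large $S$, conclusion i) holds, $\alpha=0$, and the static exponents are those of percolation.

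Let each site of an $L\times L$ torus, $L$ even, carry a spin with probability $p$, and let $H=\sum_{\langle xy\rangle}\mathbf S_x\cdot\mathbf S_y$. Let $\mathcal C(x,y)$ be the disorder average of $(-1)^{x-y}\langle\mathbf S_x\cdot\mathbf S_y\rangle$ at $T\to0$, with $\mathbf S_x=0$ on empty sites. Let $\tau(x,y)$ be the probability that $x$ and $y$ belong to the same cluster.

**Theorem.** *There is $S_0$ such that for all $S\ge S_0$, all $p\ge p_{\rm cl}$, and all $L,x,y$,*
$$(1-S^{-1/2})\,S^2\,\tau(x,y)\le \mathcal C(x,y)\le S(S+1)\,\tau(x,y).\tag1$$

Summing (1), the static structure factor $S_s(L,0,p)=L^{-2}\sum\mathcal C$ is within a factor $1+O(S^{-1/2})$ of $S^2L^{-2}\sum\tau$. The staggered magnetization is therefore within such a factor of $S\theta(p)$, uniformly in $p$, where $\theta$ is the density of the infinite cluster. Thus $\Psi$ and $\beta$ are classical.

At $p_{\rm cl}$, let $\pi_1(L)$ be the one-arm probability. Standard estimates [13] give $\sum\tau\le CL^4\pi_1(L)^2$, and show that the largest cluster has at least $cL^2\pi_1(L)$ sites with probability at least $c$. By (1), the total deficit $\sum[S(S+1)\tau-\mathcal C]$ is at most $2S^{3/2}\sum\tau$. Hence $m_{\rm cl}^2(L)\ge cS^2$ for all $L$ if $S_0$ is large.

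We do not compute $S_0$. The theorem does not cover $S=\frac12$ or the dynamical exponent.

The proof uses loops with pins. Pins, induction on their number, and the stability of their generating polynomial come from OpenAI's treatment of the ferromagnet [9], which builds on Ref. [10]. Our main tool is a bound on the stiffness lost when pins are removed. The main obstacle is that the backbone of a critical cluster contains arbitrarily long chains, on which the spins need not be ordered; the role of such rare regions was stressed in Ref. [5]. We control them by grouping defects with masses, in the spirit of Ref. [12].

Put $n=2S$ and
$$R_0=n^{1/10},\quad R_{k+1}=R_k^{1+\zeta},\quad \ell_k=\log R_k,\quad \gamma_k=A\ell_k,\quad T_k=\lceil R_k^{1+\delta/2}\rceil .$$
The constant $\delta>0$ comes from Lemma 9, and $C_1=300/\delta$. We then choose, in this order, $\zeta$ small, $A$ large, $\eta$ small and $n$ large. Constants $c,C$ do not depend on $\eta,n,L,p$. Until Lemma 9 we fix a cluster $G$ and use its graph distance, with balls $B(x,r)$.

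We begin with the loop representation [11]. Each site carries $n$ lines over a time circle of large integer length $\Theta$, corresponding to inverse temperature $\Theta/S$. Lines run upward on even sites and downward on odd sites. Each pair of lines at adjacent sites is joined by bars at rate $1/n$, and a strand meeting a bar continues on the other line. At each integer time each site carries a *vertex*: a uniform permutation of its lines, a *mark* on each line, and another uniform permutation. Each loop has weight 2, for its two staggered spin values. In particular, staggered correlations are nonnegative.

Give each mark $a$ a weight $s_a\in[0,1]$. With a priori probability $s_a$ it is *active* and cuts its line. Only uncut loops keep the weight 2, so a down spin at $a$ costs a factor $1-s_a$. A mark, vertex or site is *hard* if its weights are 1. Let $\pi a$ be the mark at which the strand from $a$ ends, with $\pi a=a$ if $a$ is inactive. Define
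$$K(a,b)=P(\pi a=b),\qquad K(a,g)=E\,g(\pi a),\qquad Q(f)=\tfrac12\sum_{a,b}K(a,b)(f_a-f_b)^2 .$$
The matrix $K$ is doubly stochastic. Sets in its arguments are summed over. A superscript $e$ means that $e$ has been made hard, and $\varepsilon_e=K^e(e,e)$.

Making a mark hard, or inserting a bar, changes the weight of a configuration by a factor of at most 2. Bars therefore have conditional intensity between $1/2n$ and $2/n$. Considering strands with no bar or one bar gives
$$K(v,v')\ge cn\tag2$$
for hard vertices adjacent in space, and in one of the two directions for hard vertices adjacent in time.

**Lemma 1.** *For $a\ne b$, the form $N_{ab}(g)=-\operatorname{Cov}(g(\pi a),g(\pi b))$ is nonnegative, and $\sum_{b\ne a}N_{ab}(g)=\operatorname{Var}g(\pi a)$. For a set $V$ of marks, $X=\#\{a\in V:\pi a\notin V\}$ satisfies*
$$E\,\xi^X\le e^{-(1-\xi)EX}\qquad(0\le\xi\le1).\tag3$$

*Proof.* A polynomial is stable if it has no zero with all variables in the upper half plane. Stability is preserved, unless the result vanishes, by nonnegative directional derivatives, real substitutions, identification of variables and limits [10].

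A gate exchanging two directed wires with probability $u$ has the polynomial
$$(1-u)(z_1+w_1)(z_2+w_2)+u(z_1+w_2)(z_2+w_1).$$
It is stable. A zero would force the pairs $z_1,z_2$ and $-w_1,-w_2$ to interlace on a circle, although the real axis separates them. Applying $\partial_z+\partial_w$ at $z=w=0$ glues two ends. It sends $(z_a+w)(z+w_b)$ to $z_a+w_b$, and sends $z+w$ to the loop weight 2.

Bars and uniform permutations are limits of networks of gates. A mark is a gate between its line and a wire with free ends. Hence $E\prod_a(z_a+w_{\pi a})$ is stable.

Differentiate in all $z$ except $z_a,z_b$, and put $w=g$. Stability of $E(z_a+g(\pi a))(z_b+g(\pi b))$ is the covariance inequality. The sum rule holds because $\sum_bg(\pi b)$ is constant. Similarly $Ez^{|V|-X}(1+z)^X$ has only real zeros. So $X$ is a sum of independent Bernoulli variables, which gives (3). ∎

This proof applies to any network. Lemmas 1 and 2 therefore remain true after adding marks anywhere, or after conditioning on part of the configuration.

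To *lower* a set $Y$ of marks means to put $s_e=\exp(-\lambda)$ on $Y$ and increase $\lambda$. The mark $e$ is active with probability $w_e=s_e\sigma_e$, where $\sigma_e=[1+(1-s_e)\varepsilon_e]^{-1}\in[\frac12,1]$. Let $Q_e(f)$ be the sum of the terms of $Q(f)$ involving $e$.

**Lemma 2.** *Lower $Y$, and suppose $\varepsilon_e\le\varepsilon$ on $Y$. If the values of $f$ on $Y$ minimize $Q$, then*
$$\partial_\lambda Q(f)\ge-2\sqrt\varepsilon\sum_{e\in Y}Q_e(f)\ge-4\sqrt\varepsilon\,Q(f).\tag4$$
*If $a\notin Y$ and $0\le g\le1$, then*
$$\Big|\partial_\lambda K(a,g)-\sum_{e\in Y}\sigma_eK(a,e)[K^e(e,g)-g_e]\Big|\le2\sqrt{\varepsilon K(a,Y)\,[2K(a,g)+6K(a,Y)]}.\tag5$$

*Proof.* Deactivating $e$ joins its two strands and doubles the weight when $\pi e=e$. Let $K^0$ be the resulting kernel, and write $N(g,g')$ for the symmetric bilinear form of $N$. For $a\ne e$,
$$(1+\varepsilon_e)[K^0(a,g)-K^e(a,g)]=K^e(a,e)[K^e(e,g)-g_e]-2N^e_{ae}(1_e,g).\tag6$$
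The contribution of $e$ to $\partial_\lambda K(a,g)$ is $\sigma_ew_e$ times (6). Since $N^e_{ae}(1_e)=\varepsilon_eK^e(a,e)$, Lemma 1 gives
$$|N^e_{ae}(1_e,g)|^2\le\varepsilon_eK^e(a,e)N^e_{ae}(g).$$

For (4), shift $f$ so that $f_e=0$, and use $Q(f)=\sum_af_a[f_a-K(a,f)]$. The first term of (6) contributes $-\sigma_ew_eIO$, where $I=\sum_af_aK^e(a,e)$ and $O=K^e(e,f)$. Minimality gives $I+O=0$ when $w_e>0$, so this is nonnegative. By Cauchy–Schwarz and the sum rule, the second term is at most
$$2w_e\sqrt\varepsilon\,\Big[\sum_af_a^2K^e(a,e)\Big]^{1/2}K^e(e,f^2)^{1/2}\le2\sqrt\varepsilon\,Q_e(f)$$
in absolute value.

For (5), decompose the covariance $N_{ae}(g)$ according to the activity of $e$, and use (6):
$$w_eN^e_{ae}(g)\le N_{ae}(g)+w_e|K^0(a,g)-K^e(a,g)|\le N_{ae}(g)+3K(a,e)+\tfrac12w_eN^e_{ae}(g).$$
Thus $\sum_{e\in Y}w_eN^e_{ae}(g)\le2K(a,g)+6K(a,Y)$. Cauchy–Schwarz finishes the proof. ∎

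Suppose that $Y$ starts hard and each mark stops at a prescribed weight. Fix $0\le f\le1$ off $Y$, and let $Q_{\min}$ be the minimum over its values on $Y$. If $\varepsilon_e\le\eta^2$ for $\lambda\le\lambda_0$, then
$$Q_{\min}(\text{final})\ge e^{-4\eta\lambda_0}Q_{\min}(0)-2|Y|e^{-\lambda_0}.\tag7$$
Here we integrated (4), using $\varepsilon_e\le1$ and $Q_e\le s_e$ after $\lambda_0$.

We also need a bound on $\varepsilon_e$. Let $v$ be the vertex containing $e$, and $s_{\min}$ its least weight. Let $X$ count the strands from $v$ that end elsewhere when $v$ is made hard. Then
$$\varepsilon_e\le\sum_{j=1}^n\frac jn(1-s_{\min})^{j-1}e^{-jEX/2n}.\tag8$$
To see this, expand in the set $D\subset v$ of down spins. Relative to $D=\emptyset$, its weight is $P^v(\pi D=D)\prod_{a\in D}(1-s_a)$. The two permutations give, for $|D|=j$,
$$P^v(\pi D=D)=E\tbinom{n-X}j\big/\tbinom nj^2\le Ee^{-jX/n}\big/\tbinom nj .$$
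Now $\varepsilon_e$ is the ratio, at $s_e=0$, of the weights of $D\ni e$ and $D\not\ni e$, and (3) gives (8). In particular, $\varepsilon_e\le4/n$ if $s_{\min}\ge\frac12$, and $\varepsilon_e\le4n^{-1/3}$ if $EX\ge n^{2/3}$.

Next we consider *static* weights, which depend only on the site. For a mark $a$ at $x$, let $q(x,y)=K(a,\text{marks at }y)$. Let $\bar f(x,t)$ be the average of $f$ over a vertex. Let $\mathcal E_t(f)$ be the part of $Q(f)$ with $a$ at time $t$, and $\mathcal E_t^U(f)$ the part with $a$ also on $U\subset G$.

**Lemma 3.** *For static weights, $q$ is symmetric and*
$$n\sum_{x,y\in U}q(x,y)[\bar f(x,t)-\bar f(y,t)]^2\le4\,\mathcal E_t^U(f).$$

*Proof.* Work in the staggered basis. Let $W=e^{-H/2S}$, let $D$ be the product of the factors ${\rm diag}(1,1-s_x)$ over all lines, and put $\mathsf T=WDW\ge0$. Obtain $\mathsf A_x$ from $\mathsf T$ by replacing the factor of one line at $x$ by $s_x|{\downarrow}\rangle\langle{\uparrow}|$, transposed if $x$ is odd, and summing over the lines.

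For $0<u<\Theta$, the total of $K$ from the vertex $(x,t)$ to $(y,t+u)$ is
$$K_u(x,y)={\rm Tr}(\mathsf T^{\Theta-u-1}\mathsf A_y^{\sf T}\mathsf T^{u-1}\mathsf A_x)/{\rm Tr}\,\mathsf T^\Theta .$$
This is a Gram matrix. Transposition shows that $K_0$ is symmetric too. For $u\neq0$, positivity gives, with sums over $x,y\in U$,
$$\sum K_u(x,y)(\phi_x-\psi_y)^2\ge\tfrac12\sum K_u(x,y)(\phi_x-\phi_y)^2 ,$$
and for $u=0$, $\psi=\phi$, this is trivial. Between distinct vertices $K(a,b)$ is constant, so averaging $f$ over vertices lowers the energy. Take $\phi=\bar f(\cdot,t)$ and $\psi=\bar f(\cdot,t+u)$, and sum over $u$. ∎

**Lemma 4.** *There is an absolute $C_0$ with the following property. Let $R\ge R_0$ and $n|U|\le R^{13}$. Let $s$ be static, and let $a$ be a mark on $U$ such that every path from its site to the boundary of $U$ visits at least $\log^2R$ hard sites. Then the strand from $a$ reaches that boundary with probability at most $e^{-c\log^2R}$. If $s'$ agrees with $s$ on $U$ at times within $R^{C_0}$ of $a$, then $\|K(a,\cdot)-K'(a,\cdot)\|_1\le R^{-20}$.*

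*Proof.* On first arriving at a hard site, the strand has conditional probability at least $e^{-8}$ of meeting no bar before the next mark. This proves the first claim. It also holds after conditioning outside $U$ or adding hard marks.

Add a set $Y$ of $N\ge2$ new hard marks, and call the resulting kernel $K^+$. Lower them. By (5) with $\varepsilon=1$,
$$|\partial_\lambda\log K(a,Y)|\le7,\qquad|\partial_\lambda K(a,g)|\le7K(a,Y)^{1/2}.$$
At $\lambda=\log N$ the law has density at most 2 with respect to the law without $Y$. At any $\lambda$, some mark of $Y$ is active with probability at most $Ne^{-\lambda}$. Taking $\lambda=\log N$, and then $e^{-\lambda}=K^+(a,Y)^{1/9}$, we obtain
$$K^+(a,Y)\le2N^7P(\text{the strand meets }Y),\qquad\|K^+(a,\cdot)-K(a,\cdot)\|_1\le CN\,K^+(a,Y)^{1/9}.\tag9$$

First let $Y$ cut all lines of $U$ at the two ends of the time window. For $s$, the $\Theta$ time translates of $a$ start disjoint strands. So the strand stays in $U$ and reaches $Y$ with probability at most $CR^{13-C_0}$. By (9), $K^+(a,Y)$ and $\|K^+-K\|_1$ are smaller than any prescribed power of $R$ once $C_0$ is large.

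Next compare $s$ and $s'$, both with $Y$ hard. Condition each on everything outside the space-time box, including the bars that cross its lateral boundary. In both systems, add hard marks on the lines of $U$ just before and after every such bar of either system. The two inner systems are now identical and decoupled from the outside. The number of added marks has moments bounded by powers of $R$. By (9) and the first claim, the averaged kernels differ by at most $e^{-c\log^2R}$.

In particular $K'^+(a,Y)$ is small too. The second inequality of (9) then removes $Y$ for $s'$. ∎

We turn to the geometry of $G$. For $k\ge2$, call $x$ *$k$-thin* if $B(x,R_k/10)\ne G$ and this ball has fewer than $R_k^{1+\delta}$ sites. Choose a maximal set of $k$-thin sites at mutual distances above $R_k$. These are the *defects* of level $k$, each of mass $2\gamma_k$.

At stage $k=2,3,\dots$, take the groups that survived stage $k-1$, and each defect of level $k$ as a further group. Merge them transitively whenever their distance is at most $R_k^3$. Every resulting group $\mathcal G$, even one with a single part, receives the mass
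$$\mu(\mathcal G)=\sum\mu(\text{parts})+23C_1\ell_kN_k(\mathcal G)-\gamma_k.\tag{10}$$
Here $N_k(\mathcal G)$ is the least number of balls of radius $R_{k-1}$ covering it. The group survives if $\mu>0$ and is deleted otherwise. For a deleted group, $N_k\le M:=A/23C_1$ and the parts have total mass at most $\gamma_k$.

A site is *$k$-good* if it is farther than $10R_k$ from all groups surviving stage $k$. Every site is 1-good. A group containing a new defect survives, so a $k$-good site is not $k$-thin.

Let $z$ be $k$-good. The survivors of stage $k-1$ that meet $B(z,4R_k)$ merge into one deleted group. Hence the sites of $B(z,3R_k)$ that are not $(k-1)$-good lie in $M$ balls of radius $11R_{k-1}$. We can therefore choose an integer $\rho=\rho_k(z)\in[R_k,2R_k]$ such that all sites at distance exactly $\rho$ from $z$ are $(k-1)$-good. Define the *blocks*
$$\Lambda_1(z)=B(z,R_1),\qquad\Lambda_k(z)=\bigcup\{\Lambda_{k-1}(z'):z'\in B(z,\rho)\text{ is }(k-1)\text{-good}\}\subset B(z,3R_k).$$
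Members of level-$k$ blocks are called *$k$-sites*. Put $V_k(z)=\Lambda_k(z)\cap B(z,R_k/5)$.

**Lemma 5.** *Let $z$ be $k$-good. Every path in $B(z,R_k)$ of diameter at least $30MR_{k-1}$ meets $\Lambda_k(z)$. If $k\ge3$ and ${\rm diam}\,G\ge R_k$, then $|V_k(z)|\ge\frac12R_{k-1}^{1+\delta}$.*

*Proof.* The first claim is trivial for $k=1$. For larger $k$ the path contains a $(k-1)$-good site $z'$, and induction applies to a subpath in $B(z',R_{k-1})$.

A site of $B(z,R_k)$ that is $i$-good for all $i<k$ lies in $\Lambda_k(z)$. Any other site of this ball lies in the *halo*, meaning the $10R_{j-1}$-neighborhood, of a group deleted at some stage $j\le k$. Such a halo is covered by $M$ balls of radius $11R_{j-1}$. Groups of stage $j$ are more than $R_j^3$ apart.

There are boundedly many stages with $R_j>R_k^{0.35}$, and each has at most one halo meeting $B(z,R_k)$. Along a geodesic from $z$, choose $z'\in B(z,R_k/10)$ farther than $2R_{k-1}$ from these halos. Then $z'$ is $(k-1)$-good, hence not $(k-1)$-thin.

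Balls grow at most quadratically. So some $r\in[R_{k-1}/10,R_{k-1}]$ satisfies $|B(z',r+R_k^{0.9})|\le2|B(z',r)|$. Consider a stage with $R_j\le R_k^{0.35}$. Each of its halos has at most $CR_j^2$ sites. The halos meeting $B(z',r)$ determine disjoint balls of radius $R_j^{5/2}$ inside the larger ball, each with at least $R_j^{5/2}$ sites. Together, these stages cover a fraction at most $C\sum_jR_j^{-1/2}<\frac12$ of $B(z',r)$. ∎

Let $\Gamma$ be a geodesic. Take static weights $s$ with both ends of $\Gamma$ hard. Take any symmetric $F\ge0$ that vanishes on pairs meeting $\Gamma$ and satisfies $F\le q^{s'}$ for all static $s'$ equal to $s$ off $\Gamma$. Let $\mathsf R(\Gamma)$ be the supremum, over $s$ and $F$, of the effective resistance between the ends in the network $q^s-F$. Subtracting $F$ will let us discard distant conductances.

By (2), a single edge has $\mathsf R\le C_*$. Let $\kappa(\Gamma)$ be the least nonnegative number with
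$$\mathsf R(\Gamma)\le C_*|\Gamma|e^{\eta\kappa(\Gamma)}.$$

We consider $k=1$ and the levels with $R_{k-1}\le{\rm diam}\,G$, and take $\Theta$ to be a large multiple of all their $T_k$. For $k$-good $z$ we prove three statements.

**(A$_k$)** Let the weights be static off $\Lambda_k(z)$ and arbitrary on it. Suppose the vertices $(y,jT_k)$, $j\in\mathbb Z$, are hard for some $y\in\Lambda_k(z)$. Then $\varepsilon_e\le4n^{-1/3}$ for all marks on $\Lambda_k(z)$. If the vertices $(x,jT_k)$ are also hard for another $x\in\Lambda_k(z)$, their union has $EX\ge n^{2/3}\Theta/T_k$.

**(B$_k$)** If $y$ is a $k$-site, the weights are static, and $s_y\ge R_k^{-1-2\delta/5}$, then $\varepsilon_e\le\eta^2/2$ at $y$.

**(C$_k$)** For $k\ge2$, every geodesic in $B(z,3R_k)$ with ends in $\Lambda_k(z)$ has $\mathsf R\le R_k^{1+\delta/4}$.

The induction runs as follows. The statements (B$_j$), $j<k$, imply (C$_k$). The statements (C$_j$), $j\le k$, imply (A$_k$). Finally (A$_k$) implies (B$_k$).

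We take the last implication first. For $s_y\ge\frac12$ use (8). Otherwise put $h=-\log(1-s_y)$, and let $\mathcal N$ count the down spins at the marks of $y$. Then $Z(s_y)/Z(0)=E_0e^{-h\mathcal N}$. Restrict this expectation to the event that the vertices $(y,jT_k)$ are up, whose probability is at least $2^{-n\Theta/T_k}$. Two applications of Jensen's inequality, with (A$_k$), give
$$hE_{s_y}\mathcal N\le\log\frac{Z(0)}{Z(s_y)}\le n\Theta\,(T_k^{-1}+4hn^{-1/3}).$$
The probability of a down spin is $(1-s_y)\varepsilon_e\sigma_e\ge\varepsilon_e/4$. Since $hT_k\ge R_k^{\delta/10}$, (B$_k$) follows.

**Lemma 6.** *Assume (B$_k$). Let a geodesic $\Gamma$ be cut at $k$-sites into pieces $\Gamma_i$. Then $\kappa(\Gamma)\le\max\kappa(\Gamma_i)+C_1\ell_k$ in either of two cases:*

*i) there are two pieces, and $\mathsf R(\Gamma_2)\le R_k^{1+\delta/4}$;*

*ii) $C_*|\Gamma|e^{\eta\max\kappa(\Gamma_i)}\le R_k^{1+\delta/8}$.*

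Case i) imposes no bound on $\mathsf R(\Gamma_1)$. This is what allows the argument to pass long chains.

*Proof.* Make the junctions hard, so that the resistance is at most $\sum\mathsf R(\Gamma_i)$. Then lower them to their original weights. Apply (4) and (7) to static functions, per line and unit time. These bounds remain valid for $q-F$, because $F$ is fixed and does not touch the junctions. By (B$_k$), $\varepsilon\le\eta^2/2$ until $\lambda_0=(1+2\delta/5)\ell_k$.

For ii), join at most $R_k^{\delta/12}$ pieces at a time. While $\sum\mathsf R(\Gamma_i)\le R_k^{1+\delta/4}$, the last term of (7) is negligible, and $\kappa$ grows by at most $9\ell_k$. At most $25/\delta$ rounds suffice. The resistance condition persists because $\eta$ is small.

For i), let $y$ be the junction and $Y$ its set of marks. For $e\in Y$, put $r=K^e(e,Y\setminus e)$ and $h=\sigma_e(1-\varepsilon_e-r)$. Then $\sum_{x\ne y}q(x,y)=e^{-\lambda}h$. As long as $\varepsilon\le\eta^2$, (5) with $g=1_Y$ gives
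$$|\partial_\lambda q(x,y)+h\,q(x,y)|\le6\eta\,q(x,y)\qquad(x\ne y).\tag{11}$$
Hence $h'\ge h(1-6\eta-h)$. Also $h(0)\ge1/\mathsf R(\Gamma_2)$. So $h\ge\frac12$ from $\lambda_1=(1+\delta/3)\ell_k$ onward.

We check that $\varepsilon\le\eta^2$ persists beyond $\lambda_0$. Keep one mark $a\in Y$ hard and lower $Y\setminus a$. Making $a$ hard changes the law by a factor of at most 2. So in this system $\varepsilon_e\le2\eta^2$ and $K^e(e,Y\setminus a)\le1-h/2$. Applying (5) with $g=1_{Y\setminus a}$ and with $g=1_a$ gives
$$r'\le-r/10\quad(\lambda\ge\lambda_1),\qquad|\varepsilon'|\le7\sqrt r .$$
Thus $r(\lambda_0)\le R_k^{-\delta/150}$, and afterwards $\varepsilon$ increases by at most $CR_k^{-\delta/300}<\eta^2/2$. By continuity, all these bounds hold for every $\lambda\ge\lambda_1$.

Fix a function $\phi$ on the sites other than $y$. Let $\mathcal Q$ be its energy in $q-F$, minimized over $\phi_y$, and let
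$$\mathcal Q_y=\min_u\sum_xq(x,y)(\phi_x-u)^2\le\mathcal Q.$$
By (4), $\mathcal Q'\ge-2\eta\mathcal Q_y$. By (11), $\mathcal Q_y$ decays at rate at least $\frac13$ after $\lambda_1$. Hence $\mathcal Q\ge(1-6\eta)e^{-2\eta\lambda_1}\mathcal Q(0)$ throughout, which proves i). ∎

**Lemma 7.** *The statements (B$_j$), $j<k$, imply (C$_k$).*

*Proof.* Put $\kappa_1=0$ and $\kappa_j=\kappa_{j-1}+C_1\ell_j+2\gamma_j\le C\ell_j$. A *step* of level $j\ge2$ is a geodesic that starts at a $(j-1)$-site, has length at most $R_{j+1}$, and has $\kappa\le\kappa_j$. Its *price* is $C_1\ell_j$. Our choices ensure
$$C_*R_{j+1}e^{\eta\kappa_j}\le R_{j-1}^{1+\delta/8}.$$
By Lemma 6 i), a geodesic made of successive steps has $\kappa$ at most their largest $\kappa$ plus their total price.

Cut a geodesic between $k$-sites at all its $k$-sites, and call the pieces *$k$-gaps*. We prove by induction that each $k$-gap is of one of two kinds.

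- A *light* gap has length at most $R_{k+1}$ and $\kappa\le\kappa_k$.
- A *heavy* gap is a succession of steps of levels at most $k$, and lies within $10R_k$ of one group surviving stage $k$. Its *load* is its total price plus $C_1\ell_{k+1}$. The loads belonging to one group sum to at most the mass of that group.

All 1-gaps are edges, hence light.

Let $\Gamma$ be a union of consecutive $(k-1)$-gaps, whose heavy members have total load $\mathcal L$. Cut each run of light gaps into pieces shorter than $2R_k$, all but the last of length at least $R_k$. By Lemma 6 ii), these pieces are steps of level $k$ with $\kappa\le\kappa_{k-1}+C_1\ell_k$. The extra term in each load pays for one run. So $\Gamma$ is a succession of steps of total price at most
$$\mathcal L+C_1\ell_k(1+|\Gamma|/R_k).\tag{12}$$
Any consecutive string of these steps with price at most $2\gamma_k$ has $\kappa\le\kappa_k$ and length at most $R_{k+1}$. It can therefore be replaced by a single step of level $k$.

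If $\Gamma\subset B(z,3R_k)$ for a $k$-good $z$, then $\mathcal L\le\gamma_k$ and (12) is at most $2\gamma_k$. This proves (C$_k$). It also shows that a $k$-gap containing a $k$-good site is light, since by Lemma 5 such a gap is shorter than $R_k$.

Any other $k$-gap $\Gamma$ lies within $10R_k$ of a single surviving group $\mathcal G$. Its heavy $(k-1)$-gaps belong to parts of $\mathcal G$. If its price is at most $2\gamma_k$, it is light. Otherwise, replace the longest initial string of price at most $2\gamma_k$ by one step. The resulting load is at most
$$\mathcal L+C_1\ell_k|\Gamma|/R_k-\gamma_k .$$
These gaps lie on one geodesic and in $N_k(\mathcal G)$ balls of radius $11R_k$, so their total length is at most $23R_kN_k(\mathcal G)$. By (10), their loads sum to at most $\mu(\mathcal G)$. ∎

**Lemma 8.** *The statements (C$_j$), $j\le k$, imply (A$_k$).*

*Proof.* Write $\Lambda=\Lambda_k(z)$. A site $x\in\Lambda$ has a chain of centers $z_1,\dots,z_k=z$, with $x\in\Lambda_1(z_1)$ and $z_{j-1}\in B(z_j,\rho_j(z_j))$. Put $V_0=\{x\}$ and $V_j=V_j(z_j)$. Define $z_j'$ and $V_j'$ likewise for $y$.

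We first prove a local inequality. Let $(V,V')$ be $(V_{j-1},V_j)$ with $j<k$, or $(V_{k-1},V'_{k-1})$ with $j=k$. Let $J$ consist of $T_j+1$ consecutive times. Suppose all marks on $\Lambda\cap B(z_j,3R_j)$ within time $R_j^{C_0}$ of $J$ are hard. Then for $0\le f\le1$ and $t,t'\in J$,
$$[\bar f(V,t)-\bar f(V',t')]^2\le n^{-3/4}R_j^{-\delta/4}\sum_{u\in J}\mathcal E_u(f)+R_j^{-3},\tag{13}$$
where $\bar f(V,t)$ is the average over $V$.

The main point is that for $v\in V$, $v'\in V'$ and $u\in J$,
$$[\bar f(v,u)-\bar f(v',u)]^2\le CR_j^{1+\delta/4}\,[\mathcal E_u(f)/n+R_j^{-5}].\tag{14}$$
For $j=1$ this follows from (2) along a path.

For $j\ge2$, let $s^0$ be the static weights that are hard on $\Lambda$ and unchanged elsewhere. Write $B^\theta=B(z_j,\rho+\theta R_{j-1})$. The sphere of radius $\rho$ consists of $(j-1)$-good sites. So by Lemma 5, a path in $B^{3/4}\setminus B^0$ that covers a radial distance $R_{j-1}/9$ visits at least $\ell_j^2$ sites of $\Lambda$.

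For pairs outside $B^{1/4}$, let $F$ be the infimum of $q^{s'}$ over static $s'$ equal to $s^0$ off $B^{1/4}$. Set $F=0$ on other pairs. By Lemma 5, the geodesics from $v$ and $v'$ toward $z_j$ meet $\Lambda_j(z_j)$ inside $B(z_j,R_j/4)$. Thus $v$ and $v'$ are joined by at most three geodesics in $B^{1/4}$ with ends in $\Lambda_j(z_j)$. By (C$_j$), their resistance in $q^{s^0}-F$ is at most $3R_j^{1+\delta/4}$.

In this network, the edges leaving $U=B^{1/2}$ have total conductance below $R_j^{-5}$. For edges starting in $B^{3/8}$, use the first claim of Lemma 4. For those starting in $U\setminus B^{3/8}$, use both claims in the region $B^{3/4}\setminus B^{1/4}$. Extend $\bar f(\cdot,u)$ by zero off $U$. Lemma 3 then gives (14), with $\mathcal E_u^U$ computed for $s^0$. Lemma 4 in the region $B^{3/4}$ replaces $s^0$ by the actual weights, with a negligible error.

Apply (14) at the time $u\in J$ of least energy, and use (2) to move $V$ and $V'$ in time. This gives (13) with coefficient
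$$\frac Cn\Big[\frac{R_j^{1+\delta/4}}{T_j}+\frac{T_j}{\min(|V|,|V'|)}\Big].$$
For $j\ge4$, Lemma 5 gives $|V|,|V'|\ge R_j^{1+3\delta/4}$. For $j\le3$ the sets are nonempty and $T_j\le n^{1/8}$. This proves (13).

We now prove the bound on $\varepsilon_e$ by induction on the number of non-hard marks on $\Lambda$. If the vertex $v=(x,t)$ containing $e$ is hard, use (8). Otherwise make it hard, and choose a hard vertex $(y,t')$ with $|t-t'|\le T_k$. Let $\Sigma_0$ consist of these two vertices. Let $\Sigma_j$ consist of the marks on $\Lambda\cap[B(z_j,3R_j)\cup B(z_j',3R_j)]$ within time $2R_j^{C_0}$ of $t$ or $t'$. These sets increase with $j$.

Let $Q_j$ be the form with $\Sigma_j$ made hard. Put $f_0=1_v$. Obtain $f_j$ from $f_{j-1}$ by minimizing $Q_j$ over the values on $\Sigma_j\setminus\Sigma_{j-1}$.

Lower $\Sigma_j\setminus\Sigma_{j-1}$ back to its original weights. Throughout, $v$ is hard, so the induction hypothesis gives $\varepsilon\le\eta^2$. Taking $e^{\lambda_0}=2R_j^{C_0+14}$ in (7) gives
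$$Q_j(f_j)+1\le R_j^{C\eta}\,[Q_{j-1}(f_{j-1})+1].$$
Since $\sum_{i\le j}\ell_i\le C\ell_j$, it follows that $Q_j(f_j)\le R_j^{C\eta}[Q_0(f_0)+1]$.

The functions $f_j$ and $f_{j-1}$ agree on $\Sigma_{j-1}$. We can therefore telescope $1=\bar f_0(x,t)-\bar f_0(y,t')$ along $V_0,\dots,V_{k-1},V'_{k-1},\dots,V'_0$, using $f_j$ at level $j$. By (13),
$$1\le2\sum_j\Big\{n^{-3/4}R_j^{C\eta-\delta/4}\,[Q_0(f_0)+1]+R_j^{-3}\Big\}^{1/2}.$$
For small $\eta$ the series converges uniformly in $k$. Hence $EX=Q_0(f_0)\ge n^{2/3}$, and (8) closes the induction.

For the last assertion of (A$_k$), take $t=t'=0$. Replace each $\Sigma_j$, and the set $v$, by the union of its $m=\Theta/T_k$ translates. The bound on $\varepsilon_e$ is now known, and the same lowering gives $Q_j(f_j)\le R_j^{C\eta}[Q_0(f_0)+m]$. Take the Euclidean norm of the $m$ telescoping identities. Each time belongs to at most two translates of $J$, so we obtain $EX\ge mn^{2/3}$. ∎

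The induction is complete, and we can remove the last pins. Let $x\ne y$ be good at every level, and let $k\geq1$ be least with $d(x,y)\le R_k$. Then $x,y\in\Lambda_k(x)$.

Let $\Pi_\vartheta$ project the spins at $x$ and $y$ onto coherent states whose staggered directions differ by an angle $\vartheta$. Put
$$Z_\vartheta={\rm Tr}\,(\Pi_\vartheta e^{-T_kH/S})^m.$$
Make the vertices $(x,jT_k)$ and $(y,jT_k)$ hard, and give all other marks weight zero. Each of the $2X$ strands between $x$ and $y$ contributes an overlap $\cos(\vartheta/2)$. By (3) and (A$_k$),
$$Z_\vartheta/Z_0=E\cos^{2X}(\vartheta/2)\le\exp[-mn^{2/3}\sin^2(\vartheta/2)].$$

Now $Z_0\le{\rm Tr}\,e^{-mT_kH/S}$, while $Z_\vartheta^{1/m}\ge\langle\Pi_\vartheta\rangle e^{-T_kE_0/S}$ for any ground state of energy $E_0$. Letting $m\to\infty$ gives
$$\langle\Pi_\vartheta\rangle\le\exp[-n^{2/3}\sin^2(\vartheta/2)].$$
With $d\Omega$ the uniform probability measure on the sphere, $(n+1)\int|\Omega\rangle\langle\Omega|\,d\Omega=1$ and $\mathbf S=(S+1)(n+1)\int\Omega\,|\Omega\rangle\langle\Omega|\,d\Omega$. Therefore
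$$(-1)^{x-y}\langle\mathbf S_x\cdot\mathbf S_y\rangle\ge(S+1)^2\,(1-Cn^{-2/3}\log n).\tag{15}$$

It remains to show that most connected pairs are good. We use the FKG inequality, the Russo–Seymour–Welsh (RSW) theorem and the finite-size criterion for site percolation [13].

**Lemma 9.** *There are absolute constants $\delta,c>0$ such that, for every $p$ and $k\ge2$, the probability that $m$ given sites are $k$-thin, with disjoint balls of radius $R_k/10$, is at most $\exp(-mR_k^c)$.*

*Proof.* Put $R=R_k$, $r=R^{1/10}$ and $b=r^{1/20}$. Thin sites exist only if $R\le10L^2$, so we may assume $r\ll L$. Call $u$ *sparse* if its cluster is not contained in $B(u,r)$ and $|B(u,r)|<r^{1+\delta_0}$. We show that, for a small $\delta_0$, this has probability at most $e^{-r^c}$.

Suppose first that, at some scale up to $b$, a $2\times1$ rectangle is crossed lengthwise with probability above the threshold of the finite-size criterion. At a scale comparable to $b^2$, the failure probability is then at most $e^{-cb}$. Except with probability $Cr^2e^{-cb}$, such crossings form a connected net throughout the lattice box of radius $r$ about $u$. A cluster with $r$ sites reaches this net within $Cb^4$ steps, and moving to a neighboring cell takes at most $Cb^4$ steps. So $|B(u,r)|\ge c(r/b^4)^2=cr^{8/5}$.

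Otherwise RSW gives vacant circuits with positive probability at all scales up to $b$. An occupied arm of length $b$ then has probability at most $b^{-c}$. Explore the spheres about $u$ in order. If $u$ is sparse, at least half of them have at most $2r^{\delta_0}\le b^c/2$ sites. After each such sphere, with conditional probability at least $\frac12$, none of its sites has an arm of length $b$ through unexplored sites. In that case the exploration ends within $5b^2$ steps. So sparseness has probability at most $2^{-cr/b^2}$.

Take $\delta=\delta_0/20$. In a thin ball, consider sites spaced $3r$ apart along a radial geodesic. Their $r$-balls are disjoint, so counting volume shows that at least $R^{4/5}$ of them are sparse.

Tile the torus by rectangles with sides between $r$ and $2r$. Each of the $m$ balls has sparse sites in at least $4r^2$ tiles, and each tile meets at most $4r^2$ balls. By Hall's theorem we can choose one sparse site per ball, in distinct tiles. There are at most $(CR^2)^m$ choices, and a fixed fraction of the chosen events are independent. This proves the lemma. ∎

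Suppose $x$ is not $k$-good, and consider a surviving group within $10R_k$ of $x$. Its merging history gives a tree on its defects, in which an edge created at stage $i$ has length at most $R_i^3$. Each such edge can be charged to a different part in that merger.

Delete the long edges and walk around the remaining subtrees. This shows that any group of stage $j$ in the history has
$$N_j\le1+2\sum_{\rm edges}\min(1,R_i^3/R_{j-1}).$$
Summed over $j\ge i$, one edge thus contributes at most $C_2\ell_i$ to the middle terms of (10), where $C_2$ depends only on $\delta$ and $\zeta$.

Choose $A\ge46C_1+4(C_2+20)$. Apart from the edge contributions, each group of stage $j$ then contributes at most $-\gamma_j/2$. An edge charged to an older group is paid for by that contribution. An edge charged to a new defect of level $j$ is paid for by adding $\gamma_j$. Survival therefore implies
$$\sum_{\rm defects}3\gamma_j-\sum_{\rm edges}20\ell_i-\tfrac12\gamma_k>0.\tag{16}$$

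Call a labelled tree with these properties a *witness* $\mathcal W$. Let $E_{\mathcal W}$ be the event that its sites are thin at their levels, with disjoint balls at each level. This event is determined within lattice distance $\varrho=11R_k\prod_{\rm edges}R_i^3$ of $x$. By Lemma 9, Hölder's inequality over the levels (using $\sum_{j\ge2}j^{-2}<1$), and (16),
$$P(E_{\mathcal W})\le R_k^{-A/2}\prod_{\rm defects}e^{3\gamma_j-R_j^c/j^2}\prod_{\rm edges}R_i^{-20}.$$
There are at most $4^m$ plane trees on $m$ points, $CR_k^2$ positions for the root, and $CR_i^6$ displacements for an edge of stage $i$. Summing over all witnesses and all $k$ gives
$$\sum_{\mathcal W}\varrho^2P(E_{\mathcal W})\le1/n .$$

For $p\ge p_{\rm cl}$ we have $\pi_1(r)\ge c/r$, and RSW with FKG gives $\tau(x,y)\ge c|x-y|^{-2}$. We claim that
$$P(E_{\mathcal W},\,x\leftrightarrow y)\le C\varrho^2P(E_{\mathcal W})\,\tau(x,y).$$
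If $|x-y|\le10\varrho$ or $\varrho\ge L/100$, this follows from the bound on $\tau$. Otherwise $E_{\mathcal W}$ is independent of the event that $y$ is joined from outside to the box of radius $\varrho$ about $x$. That event, an occupied circuit around the box, and an arm from $x$ together imply $x\leftrightarrow y$. FKG then gives the claim.

Thus, given $x\leftrightarrow y$, both sites are good at every level with probability at least $1-C/n$. Such pairs satisfy (15). Other connected pairs contribute nonnegatively, and spins in different clusters are uncorrelated. This proves the lower bound in (1) for large $S$. The case $x=y$ and the upper bound follow from $\|\mathbf S_x\cdot\mathbf S_y\|\le S(S+1)$. ∎

Any dependence of $\beta$ and $\Psi$ on the spin, of the kind proposed in Refs. [1,3], is therefore confined to finitely many values of $S$.

---

[1] K. Kato, S. Todo, K. Harada, N. Kawashima, S. Miyashita and H. Takayama, Phys. Rev. Lett. **84**, 4204 (2000).

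[2] A. W. Sandvik, Phys. Rev. Lett. **86**, 3209 (2001).

[3] S. Todo, H. Takayama and N. Kawashima, Phys. Rev. Lett. **86**, 3210 (2001).

[4] A. W. Sandvik, Phys. Rev. B **66**, 024418 (2002).

[5] N. Bray-Ali, J. E. Moore, T. Senthil and A. Vishwanath, cond-mat/0507587; T. Vojta and J. Schmalian, cond-mat/0508211.

[6] E. J. Neves and J. F. Perez, Phys. Lett. A **114**, 331 (1986); T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988); N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[7] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[8] P. Dario and C. Garban, *Phase transitions for the XY model in non-uniformly elliptic and Poisson–Voronoi environments* (2025).

[9] OpenAI, *Spontaneous magnetization in the quantum Heisenberg ferromagnet*, preprint, github.com/openai/math (2026).

[10] J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009).

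[11] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[12] H. Kesten, V. Sidoravicius and M. E. Vares, *Oriented percolation in a random environment*, Electron. J. Probab. **27** (2022).

[13] H. Kesten, *Percolation Theory for Mathematicians* (Birkhäuser, 1982); Probab. Theory Relat. Fields **73**, 369 (1986); C. Borgs, J. T. Chayes, H. Kesten and J. Spencer, Random Struct. Algorithms **15**, 368 (1999).
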